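# Stochastic homogenization of general nonconvex Hamilton–Jacobi equations under finite range of dependence and weak mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that coercive Hamilton–Jacobi equations homogenize almost surely in stationary random media with finite range of dependence, in every dimension $d\ge2$. No assumption is made on the shape of the Hamiltonian. The result covers first-order equations and the standard classes of viscous equations, including degenerate ones. Finite range of dependence can be replaced by decay of a scale-invariant mixing coefficient like a fixed power of $1/\log L$. This is sharp up to the value of the power: almost sure homogenization can fail at the rate $1/\log L$.

## 1. Introduction

Consider the equation with random coefficients
$$
\partial_tu^\varepsilon-\varepsilon\operatorname{tr}\big(A(x/\varepsilon)D^2u^\varepsilon\big)+H(Du^\varepsilon,x/\varepsilon)=0\ \text{ in }(0,\infty)\times\mathbb R^d,\qquad u^\varepsilon(0,\cdot)=g. \tag{1.1}
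$$

### 1.1. Previous results

In general stationary ergodic media, (1.1) is known to homogenize in the following situations.

- $H$ is convex in the gradient: Souganidis [S] and Rezakhanlou–Tarver [RT] for $A=0$, and Lions–Souganidis [LS] and Kosygina–Rezakhanlou–Varadhan [KRV] in the viscous case.
- $A=0$, and $H$ is quasiconvex [AS] or is assembled in special ways from quasiconvex and quasiconcave pieces [ATY1, QTY, G2].
- $d=1$ [ATY2, G1, D, KY, J].

For $d\ge2$ there is no general theorem of this kind. Ziliotto [Z] found a first-order counterexample, which Feldman and Souganidis [FS] extended to Hamiltonians with a strict saddle point. Feldman, Fermanian and Ziliotto [FFZ] gave a viscous counterexample, and Jin [J] recently gave a viscous quasiconvex one.

All these examples use long-range correlations. They leave open whether nonconvex equations homogenize in i.i.d. media, or more generally under finite range of dependence; see [FS], [GZ, Section 4] and [DSZ]. The best results in that setting need special structure. Armstrong and Cardaliaguet [AC] treat positively homogeneous Hamiltonians, also with second-order terms. Feldman and Souganidis [FS] treat Hamiltonians with strictly star-shaped sublevel sets. Davini, Saona and Ziliotto [DSZ] treat noncoercive first-order equations with oriented dynamics.

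This paper answers the question for general coercive Hamiltonians.

### 1.2. Results

Balls $B(x,r)$ are closed, and $B_r=B(0,r)$. All bounds and moduli in the following assumptions are deterministic.

We assume that $A=\sigma\sigma^T$, where the matrix field $\sigma$ is bounded and Lipschitz. We assume that $H$ is bounded and uniformly continuous on $B_R\times\mathbb R^d$ for each $R$, and that $H(p,x)\to+\infty$ uniformly as $|p|\to\infty$. We also assume that **one** of the following holds.

**(I) First order.** $A=0$.

**(II) Superlinear Hamiltonian, possibly degenerate diffusion.** For some $m>1$ and $\Lambda\ge1$,
$$
\Lambda^{-1}|p|^m-\Lambda\le H(p,x)\le\Lambda(1+|p|^m),
$$
$$
|H(p,x)-H(q,y)|\le\Lambda(1+|p|+|q|)^{m-1}|p-q|+\Lambda(1+|p|^m)|x-y|.
$$

**(III) Lipschitz Hamiltonian, uniformly elliptic diffusion.** For some $\Lambda\ge1$, we have $A\ge\Lambda^{-1}I$ and
$$
|H(p,x)-H(q,y)|\le\Lambda|p-q|+\Lambda(1+|p|)|x-y|. \tag{1.2}
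$$

The law of $(\sigma,H)$ is assumed invariant under translations by $\mathbb Z^d$. Let $\mathcal F(U)$ be the $\sigma$-field generated by $\sigma(x)$ and $H(p,x)$ for $x\in U$, $p\in\mathbb R^d$. Put
$$
\alpha(L)=\sup\big\{|\mathbb P(E\cap E')-\mathbb P(E)\mathbb P(E')|:\ E\in\mathcal F(B_L),\ E'\in\mathcal F(\mathbb R^d\setminus B_{2L})\big\}.
$$
Our mixing assumption is
$$
\alpha(L)=O(\rho(L))\quad\text{as }L\to\infty,\qquad\text{where }\rho(L):=(\log L)^{-150d}. \tag{M}
$$
Under finite range of dependence, $\alpha(L)=0$ for large $L$, so (M) holds.

**Theorem 1.** *Let $d\ge2$, and assume the above, including (M). There is a deterministic, continuous, coercive function $\overline H$ for which the following holds almost surely. For every uniformly continuous $g$, the solutions of (1.1) converge locally uniformly on $[0,\infty)\times\mathbb R^d$, as $\varepsilon\to0$, to the solution of*
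$$
\partial_t\bar u+\overline H(D\bar u)=0,\qquad \bar u(0,\cdot)=g.
$$

For example, $\partial_tu+G(Du)+V(x/\varepsilon)=0$ homogenizes for every continuous coercive $G$ and every bounded, uniformly continuous, stationary $V$ with finite range of dependence.

The exponent $150d$ is not optimized, but the logarithmic scale is the correct one.

**Theorem 2.** *In dimension $2$ there is a stationary Hamiltonian satisfying (II), with $\alpha(L)=O(1/\log L)$, such that for $g=0$, and for both $A=0$ and $A=I$, almost surely*
$$
\liminf_{\varepsilon\to0}u^\varepsilon(1,0)\le-\tfrac14,\qquad \limsup_{\varepsilon\to0}u^\varepsilon(1,0)\ge\tfrac14 .
$$

### 1.3. Outline

We define upper and lower effective Hamiltonians $h^-\le h^+$ by requiring deviations at scale $L$ to have probability $O(\rho(L))$. The task is to show that $h^-=h^+$.

1. A finite-size criterion propagates a bound from one scale to all larger scales. The only obstruction is a point defect that supports a conical supersolution (Section 4).
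2. Where $h^+$ has a nonzero gradient, information travels with nonzero velocity. Favorable fluctuations of positive probability would then lower $h^+$ strictly. So there are no macroscopic fluctuations except where $h^+$ is locally constant (Section 5).
3. A conical defect raises $h^-$ throughout a convex set of slopes, provided $h^-$ is large on the boundary of that set (Section 6).
4. A topological argument in the space of slopes combines these facts (Section 7).

The proof uses neither a subadditive quantity nor a concentration inequality. Step 1 uses the familiar "two bad boxes" recursion of multiscale analysis. Step 2 is in the spirit of strict inequalities in percolation [AG, BK]. The macroscopic effect of point defects is known from convex problems [AL]. The reduction to affine data goes back to [LPV]; see also [DK]. Theorem 2 is a thinned version of the constructions in [Z, FFZ].

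## 2. Properties of the solution semigroup

Let $S_tf$ be the viscosity solution at time $t$ of (1.1) with $\varepsilon=1$ and initial datum $f$. Let $\mathcal U_R$ be the set of uniformly continuous $f$ satisfying $|f(x)-f(y)|\le R(1+|x-y|)$ for all $x,y$.

In case (I) we assume for now that $H$ is Lipschitz on each $B_R\times\mathbb R^d$. This restriction is removed in Section 7.

**Lemma 2.1.** *For each $R$ there is a deterministic $C_R\ge1$ such that the following hold for $f,g\in\mathcal U_R$.*

- **(S1)** *$(S_t)$ is an order-preserving semigroup that commutes with addition of constants. The function $(t,x)\mapsto S_tf(x)$ is uniformly continuous on each $[0,T]\times\mathbb R^d$.*
- **(S2)** *$|S_tf(x)-S_sf(y)|\le C_R(1+|t-s|+|x-y|)$ for all $s,t\ge0$ and all $x,y$.*
- **(S3)** *For $t\ge1$, $\ S_tf(x)-S_tg(x)\le\max_{B(x,C_Rt)}(f-g)+C_R$.*
- **(S4)** *For $t\ge1$ and deterministic $f$, the variable $S_tf(x)$ differs by at most $C_R$ from an $\mathcal F(B(x,C_Rt))$-measurable variable.*
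- **(S5)** *For $z\in\mathbb Z^d$ and deterministic $f$, the variables $S_t[f(\cdot-z)](z)$ and $S_tf(0)$ have the same law.*

*Proof.* We use two known facts.

- In cases (I) and (II), the Cauchy problem with uniformly continuous data is well posed and satisfies comparison. If $|Df|,|D^2f|\le R$, the solution is Lipschitz on $[0,\infty)\times\mathbb R^d$, with a constant depending only on $R$ and the structural bounds [DK, Theorems 2.5 and 2.8, Remark 2.9].
- If $\sigma$ is bounded and Lipschitz, $H(0,\cdot)$ is bounded and (1.2) holds, then well-posedness and comparison, including comparison on bounded cylinders, are classical [CIL].

These give (S1). By stability, solutions depend continuously on the coefficients, so they are measurable. Stationarity gives (S5).

Mollifying $f\in\mathcal U_R$ at unit scale changes $f$, and hence $S_tf$, by at most $2R$. So for (S2)–(S4) we may assume that the first and second derivatives of $f$ and $g$ are bounded by $CR$. Comparison then gives $|\partial_tS_tf|\le C$. In cases (I) and (II), (S2) follows from the quoted Lipschitz bound.

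In case (III), fix $t>0$. The function $U=S_tf$ satisfies
$$
|-\operatorname{tr}(AD^2U)+H(DU,\cdot)|\le C_1
$$
in the viscosity sense. Choose $M>\|Df\|_\infty$ such that $H(p,\cdot)\ge C_1+1$ for $|p|=M$. Given $x$, the function $U(y)-M|y-x|$ attains its maximum at some $y_0$. The subsolution inequality forces $|y_0-x|\le r_0$, where $r_0\ge1$ is a deterministic upper bound for $M\operatorname{tr}A$. Thus $W=U(y_0)+4Mr_0-U$ is nonnegative on $B(x,4r_0)$, and
$$
W(y_0)=4Mr_0,\qquad |\operatorname{tr}(AD^2W)|\le C+\Lambda|DW|.
$$
The Krylov–Safonov Harnack inequality for viscosity solutions [T] gives $\sup_{B(x,r_0)}W\le C(1+W(y_0))$. So the oscillation of $U$ on unit balls is bounded independently of $t$, which proves (S2).

For (S3) and (S4) we may assume (1.2), with a constant depending on $R$. Indeed, in cases (I) and (II) we can compose $H(\cdot,x)$ with the projection onto a ball containing the gradients of the two solutions.

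Take $c_0$ large and $r=(c_0+1)t$. Suppose $u,v$ solve the same equation in the interior of $[0,t]\times B(x,r)$, and that $|u(s,\cdot)-u(0,\cdot)|+|v(s,\cdot)-v(0,\cdot)|\le C_2s$. Then
$$
v(s,y)+\max_{B(x,r)}(u-v)(0,\cdot)+C_2t\exp\big(c_0s+\sqrt{1+|y-x|^2}-r\big)
$$
is a supersolution that dominates $u$ on the parabolic boundary. At $(t,x)$ its last term is $C_2te^{1-t}\le C_2$. This proves (S3).

For (S4), multiply $H$ and $\sigma$ by a $1$-Lipschitz cutoff equal to $1$ on $B(x,r)$ and supported in $B(x,r+1)$. The solution of this equation with datum $f$ is $\mathcal F(B(x,r+1))$-measurable. Compare it with the original solution in both directions, using the same barrier. ∎

Sections 3–6 use only (S1)–(S5) and (M). The letters $C,c$ denote positive deterministic constants that may change from line to line.

## 3. Upper and lower effective Hamiltonians

The letter $K$ always denotes a nonempty compact convex subset of $\mathbb R^d$. Put $\ell_K(y)=\max_{q\in K}q\cdot y$ and
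$$
X_t(K,x)=-\frac1t\,S_t[\ell_K(\cdot-x)](x),\qquad X_t(K)=X_t(K,0).
$$
We write $p$ for $\{p\}$, so that $S_t\ell_p(x)=p\cdot x-tX_t(p,x)$.

Let $K,K'\subset B_R$ and $t,t'\ge1$. Properties (S2) and (S3) give $|X_t(K,x)|\le C$ and
$$
|X_t(K,x)-X_{t'}(K',x')|\le C\Big(d_{\mathcal H}(K,K')+\frac{1+|x-x'|+|t-t'|}{t}\Big), \tag{3.1}
$$
where $d_{\mathcal H}$ is the Hausdorff distance and $C=C(R)$. By monotonicity, $X_t(K,x)\le X_t(q,x)$ for $q\in K$.

Define
$$
h^+(K)=\inf\{\lambda:\mathbb P(X_L(K)>\lambda)=O(\rho(L))\},
$$
$$
h^-(p)=\sup\{\lambda:\mathbb P(X_L(p)<\lambda)=O(\rho(L))\},
$$
where $L\to\infty$. The functions $p\mapsto h^\pm(p)$ are finite and locally Lipschitz, and $h^-\le h^+$. Moreover,
$$
h^+(K)\le h^+(q)\qquad\text{for all }q\in K. \tag{3.2}
$$

**Reflection.** The semigroup $\widehat S_tf=-S_t(-f)$ also satisfies (S1)–(S5). For it,
$$
\widehat X_t(p,x)=-X_t(-p,x),\qquad \widehat h^\pm(p)=-h^\mp(-p).
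$$
Every statement in Sections 3–6 therefore has a reflected version.

**Lemma 3.1 (decoupling).** *For each $R$ there is $Q=Q(R)\ge1$ with the following property. Let $L\ge2$ and $K,K'\subset B_R$, and let $z_1,\dots,z_n\in\mathbb Z^d$ have mutual distances at least $QL$.*

(a) *For every $\lambda$,*
$$
\mathbb P\big(X_L(K,z_1)>\lambda+\tfrac QL,\ X_L(K',z_2)>\lambda+\tfrac QL\big)\le\mathbb P(X_L(K)>\lambda)\,\mathbb P(X_L(K')>\lambda)+Q\rho(L).
$$

(b) *If $\mathbb P(X_L(K)>\lambda)\ge\theta>0$, then*
$$
\mathbb P\big(X_L(K,z_i)\le\lambda-\tfrac QL\text{ for all }i\big)\le e^{-n\theta}+Q\rho(L)/\theta .
$$

*Proof.* By (S4), the variable at $z_i$ is within $C/L$ of an $\mathcal F(B(z_i,CL))$-measurable variable $Y_i$. Take $Q\ge4C$ so large that $\alpha(CL)\le Q\rho(L)$ for $L\ge2$.

For (a), apply the mixing bound to the events $\{Y_i>\lambda+C/L\}$ and use (S5).

For (b), let $P_j$ be the probability that $Y_i\le\lambda-C/L$ for all $i\le j$. Then $P_{j+1}\le(1-\theta)P_j+Q\rho(L)$, and the claim follows by iteration. ∎

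For Lipschitz $g$, set $u_L(t,x)=L^{-1}S_{Lt}[Lg(\cdot/L)](Lx)$. This is the solution of (1.1) with $\varepsilon=1/L$.

**Lemma 3.2.** *There is an event $\Omega_0$ of probability one on which the following holds for every Lipschitz $g$. Every sequence $L\to\infty$ has a subsequence along which $u_L$ converges locally uniformly. The limit $u$ is Lipschitz, with a deterministic bound depending on the Lipschitz constant of $g$. It satisfies $u(0,\cdot)=g$ and, in the viscosity sense,*
$$
\partial_tu+h^+(Du)\ge0,\qquad \partial_tu+h^-(Du)\le0 .
$$

*Proof.* For each $a>1$ we have $\sum_k\rho(a^k)<\infty$. Apply Borel–Cantelli along $L=a^k$, for rational $a,p,x$, at a lattice point nearest to $Lx$. Then let $a\downarrow1$ and use (3.1). This gives an event $\Omega_0$ of probability one on which, for all $p,x\in\mathbb R^d$,
$$
h^-(p)\le\liminf_{L\to\infty}X_L(p,Lx)\le\limsup_{L\to\infty}X_L(p,Lx)\le h^+(p). \tag{3.3}
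$$

Compactness and the Lipschitz bound follow from (S2). By (S1)–(S3), for $1/L\le s\le t$,
$$
u_L(t,x)\ge-sX_{Ls}(p,Lx)+\min_{|y-x|\le Cs}\big[u_L(t-s,y)-p\cdot(y-x)\big]-C/L. \tag{3.4}
$$
Suppose a smooth $\varphi$ touches $u$ from below at $(t,x)$, with $t>0$. Take $p=D\varphi(t,x)$ and fix a small $s>0$. Letting $L\to\infty$ in (3.4) gives
$$
u(t,x)\ge-sh^+(p)+u(t,x)-s\,\partial_t\varphi(t,x)-O(s^2).
$$
Divide by $s$ and let $s\to0$ to obtain the supersolution inequality. The subsolution inequality follows by reflection. ∎

## 4. A finite-size criterion

Let $\Sigma\subset\mathbb R^d$ be a nonempty compact set of slopes, and let $r\in(0,1]$. Write $\Sigma_r=\Sigma+B_r$. Let $N(\Sigma,r)$ be the least number of balls of radius $r/2$, centered in $\Sigma$, that cover $\Sigma$. Define
$$
\mathcal K(\Sigma)=\{K:\ K\cap\Sigma\neq\emptyset,\ \ \partial K\cap\Sigma=\emptyset\}.
$$

The next lemma is deterministic. It says that a bad event at scale $T$ requires either two separated bad events at a smaller scale or a bad cone.

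**Lemma 4.1.** *Let $R\ge1$ and $Q=Q(R)$. There are constants $C_0,R',\eta_0>0$, depending only on $R$ and the standing assumptions, with the following property. Suppose that $\Sigma_r\subset B_R$, $|\lambda|\le R$, and*
$$
0<\eta\le\min\{\eta_0,\ r/2,\ e^{-5N(\Sigma,r)}\},\qquad L\ge\eta^{-1},\qquad T\ge\eta^{-7}L. \tag{4.1}
$$
*If $X_T(p)>\lambda+C_0\eta$ for some $p\in\Sigma_r$, then at least one of the following holds.*

(i) *There are $q_1,q_2\in\Sigma_r$ and $x_1,x_2\in B_{C_0T/\eta}$ with $|x_1-x_2|\ge2QL$ and $X_L(q_i,x_i)>\lambda$ for $i=1,2$.*

(ii) *There are $z\in B_{C_0T/\eta}$ and $K\in\mathcal K(\Sigma)$ with $K\subset B_{R'}$ and $X_{L/\eta}(K,z)>\lambda$.*

*Proof.* Put $\mu=\lambda+C_1\eta$, with $C_1$ large. We choose $C_1$, then $C_0$, and finally a small $\eta_0\le1/C_1$. Since $|\mu|\le R+1$, the constants $C$ below do not depend on these choices.

Move $p$ toward $\Sigma$ by at most $2\eta$. By (3.1), if $C_0$ is large enough we may then assume
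$$
\operatorname{dist}(p,\Sigma)\le r-2\eta,\qquad X_T(p)\ge\mu+2\eta .
$$

*Step 1: a time-independent supersolution.* Define
$$
v(x)=\min_{0\le t\le T}\big(S_t\ell_p(x)+\mu t\big),\qquad w=v-\ell_p .
$$
Then $v\in\mathcal U_C$, $w\ge-CT$ and $w(0)\le-2\eta T$. We claim that
$$
S_sv(x)\le v(x)-\mu s\qquad\text{if } w(x)\le-\eta T\text{ and }0\le s\le L/\eta. \tag{4.2}
$$
Indeed, a minimizing time $t$ for $v(x)$ satisfies $C(1+t)\ge\eta T\ge\eta^{-6}L$, so $t\ge L/\eta\ge s$. Now apply $S_s$ to the inequality $v\le S_{t-s}\ell_p+\mu(t-s)$ and evaluate at $x$.

Suppose next that $w(x)\le-\eta T$, that $q\in\Sigma_r$, and that
$$
v(x+y)\ge v(x)+q\cdot y-\frac\eta L|y|^2\quad\text{for all }y. \tag{4.3}
$$
By (S3), $S_Lv(x)\ge v(x)-LX_L(q,x)-C\eta L$. Together with (4.2), this gives
$$
X_L(q,x)\ge\mu-C\eta>\lambda. \tag{4.4}
$$

*Step 2: a first bad point.* Let $z$ minimize $w(x)+\eta\sqrt{T^2+|x|^2}$. Then $w(z)\le-2\eta T$ and $|z|\le CT/\eta$. Also, for some $p'$ with $|p'-p|\le\eta$,
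$$
v(z+y)\ge v(z)+p'\cdot y-|y|^2/T\quad\text{for all }y. \tag{4.5}
$$
Since $\operatorname{dist}(p',\Sigma)\le r-\eta$, (4.4) gives $X_L(p',z)>\lambda$. From now on assume that (i) fails.

*Step 3: a Harnack inequality in the slope variable.* Define
$$
F(q)=\sup_{y\ne0}\frac{v(z)+q\cdot y-C_2L-v(z+y)}{|y|^2},\qquad q\in\mathbb R^d .
$$
Here $C_2=C_2(R)$ is chosen so that the numerator is negative whenever $|q|\le R$ and $|y|\le2QL$. For every $q$, the numerator is negative near $y=0$ and grows at most linearly. Hence $F$ is finite. It is convex, so it is locally Lipschitz. By (4.5), $F(p')\le1/T$.

Set $\kappa_-=\eta^{-2}/T$ and $\kappa_+=\eta/L$. Suppose that
$$
\operatorname{dist}(q,\Sigma)<r,\qquad \kappa_-<F(q)<\kappa_+ .
$$
The supremum defining $F(q)$ is then attained at some $y$ with
$$
2QL<|y|\le C/F(q)\le C\eta^2T .
$$
At $x=z+y$ we have $w(x)\le w(z)+C(1+|y|)\le-\eta T$. A paraboloid with Hessian $-2F(q)I$ touches $v$ from below at $x$, and its slope there is $q-2F(q)y$. So (4.3) holds with this slope. If the slope belonged to $\Sigma_r$, then (4.4) would give alternative (i), with the points $z$ and $x$. Therefore
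$$
2F(q)|y|>r-\operatorname{dist}(q,\Sigma).
$$
If $F$ is differentiable at $q$, then $DF(q)=y/|y|^2$, so $|DF(q)|/F(q)=1/(F(q)|y|)$.

It follows that the locally Lipschitz function
$$
G=\log\min\{\max\{F,\kappa_-\},\kappa_+\}
$$
satisfies
$$
|DG(q)|\le\frac2{r-\operatorname{dist}(q,\Sigma)}\qquad\text{for a.e. }q\text{ with }\operatorname{dist}(q,\Sigma)<r. \tag{4.6}
$$
The right side is continuous, so this bound can be integrated along every segment in that open set.

*Step 4: choice of $K$.* Let $p''$ be a point of $\Sigma$ nearest to $p'$. Since $G(p')=\log\kappa_-$, (4.6) gives
$$
G(p'')\le\log\kappa_-+\int_0^{r-\eta}\frac{2\,ds}{\eta+s}\le\log(\eta^{-4}/T).
$$
By (4.6) again, $G$ has oscillation at most $4$ on each ball of radius $r/2$ centered in $\Sigma$. So $G(\Sigma)$ has Lebesgue measure at most $4N(\Sigma,r)<\log(1/\eta)$. We can therefore choose
$$
\kappa\in(\eta^{-4}/T,\ \eta^{-5}/T)\quad\text{with}\quad\log\kappa\notin G(\Sigma).
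$$
Note that $\kappa_-<\kappa<\eta^2/L<\kappa_+$. Hence $F(p'')<\kappa$, and $F\neq\kappa$ on $\Sigma$. The closed convex set $K=\{F\le\kappa\}$ thus meets $\Sigma$, while its boundary does not.

For all $q\in K$ and all $y$,
$$
v(z+y)\ge v(z)+q\cdot y-C_2L-\eta^2|y|^2/L. \tag{4.7}
$$
Taking $y=Lq/|q|$ and using $v\in\mathcal U_C$ shows that $K\subset B_{R'}$ for some $R'=R'(R)$. In particular $K\in\mathcal K(\Sigma)$.

Maximize (4.7) over $q\in K$ and apply (S3) at time $s=L/\eta$. This gives
$$
S_sv(z)\ge v(z)-sX_s(K,z)-CL .
$$
By (4.2), $X_s(K,z)\ge\mu-C\eta>\lambda$. This is (ii). ∎

**Proposition 4.2.** *For each $R\ge1$ there is $\delta_0>0$ with the following property. Let $\Sigma_r\subset B_R$, $|\nu|\le R-1$, and $0<\delta\le\min\{\delta_0,r,e^{-5N(\Sigma,r)}\}$. Suppose that*
$$
\sup_{K\in\mathcal K(\Sigma)}h^+(K)<\nu
\qquad\text{and}\qquad
\liminf_{L\to\infty}\ \sup_{q\in\Sigma_r}\mathbb P(X_L(q)>\nu)<\delta^{200d}.
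$$
*Then $h^+\le\nu+\delta$ on $\Sigma_r$.*

*Proof.* Write $\pi(L,\lambda)=\sup_{q\in\Sigma_r}\mathbb P(X_L(q)>\lambda)$.

*A recursive inequality.* The family $\{K\in\mathcal K(\Sigma):K\subset B_{R'}\}$ is totally bounded for $d_{\mathcal H}$. Take a sufficiently fine finite net in it, and use (3.1) and the first hypothesis. We find $M<\infty$ such that, for all $s\ge2$ and $z\in\mathbb Z^d$, outside an event of probability at most $M\rho(s)$,
$$
X_s(K,z)\le\nu\quad\text{for every $K$ in this family}. \tag{4.8}
$$

Let $\lambda\in[\nu,\nu+\frac12]$, and let $\eta,L,T$ satisfy (4.1), with $\eta_0$ decreased if necessary. Apply Lemma 4.1 at level $\lambda+C\eta$, with $C=C(R)$ large. Round the spatial points in its conclusion to the lattice $\lfloor\eta L\rfloor\mathbb Z^d$, and round $q_1,q_2$ to an $\eta$-net of $\Sigma_r$. There are at most $C(T/(\eta^3L))^d$ possible pairs of a rounded point and a rounded slope.

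By (3.1), alternative (i) produces two rounded points at distance at least $QL$ where $X_L>\lambda+Q/L$. Alternative (ii) produces a rounded point where (4.8) fails with $s=L/\eta$. Lemma 3.1(a) and a union bound give, after enlarging $M$,
$$
\pi(T,\lambda+C_3\eta)\le C_3\Big(\frac T{\eta^3L}\Big)^{2d}\big(\pi(L,\lambda)^2+M\rho(L)\big). \tag{4.9}
$$
Here $C_3=C_3(R)$, and $M$ is independent of $\eta,L,T,\lambda$.

*Iteration.* Put $k_0=\lceil\delta^{-2}\rceil$. If $\delta_0\le1/4$, then $\delta^{200d}\le k_0^{-80d}$. By the second hypothesis we can choose $L_{k_0}$ with
$$
\pi(L_{k_0},\nu)\le k_0^{-80d},\qquad\log L_{k_0}\ge\max\{k_0,M\}.
$$
For $k\ge k_0$ set
$$
\eta_k=k^{-2},\qquad L_{k+1}=k^{14}L_k,\qquad\lambda_{k_0}=\nu,\qquad\lambda_{k+1}=\lambda_k+C_3\eta_k .
$$
If $\delta_0$ is small, then $\lambda_k\le\nu+2C_3\delta^2\le\nu+\delta/2$. Also $\log L_k\ge\max\{k,M\}$, so $M\rho(L_k)\le k^{-149d}$.

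Suppose that $\pi(L_k,\lambda_k)\le k^{-80d}$, and let $T\in[L_{k+1},L_{k+2}]$. The triple $(\eta_k,L_k,T)$ satisfies (4.1), and $T/(\eta_k^3L_k)\le2^{14}k^{34}$. Therefore
$$
\pi(T,\lambda_{k+1})\le Ck^{68d}\big(k^{-160d}+k^{-149d}\big)\le(k+1)^{-80d},
$$
provided $\delta_0=\delta_0(R)$ is small enough. By induction, this estimate holds for all $k\ge k_0$. Since $\log L_{k+2}=O(k\log k)$, we obtain
$$
\pi(T,\nu+\delta/2)=O\big((\log T)^{-75d}\big)\qquad\text{as }T\to\infty.
$$

*Recovering the full rate.* Apply (4.9) once more, with the fixed value $\eta=\eta_{k_0}$, and with $L=\eta^7T$ and $\lambda=\nu+\delta/2$. The last bound gets squared, and we obtain $\pi(T,\nu+\delta)=O(\rho(T))$. ∎

**Corollary 4.3.** *Let $\Sigma$ be nonempty and compact. Suppose that*

(a) *$h^+(K)\le\nu$ for every $K\in\mathcal K(\Sigma)$;*

(b) *$\liminf_{L\to\infty}\sup_{q\in\Sigma}\mathbb P(X_L(q)>\nu+\gamma)=0$ for every $\gamma>0$.*

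*Then $h^+\le\nu$ on $\Sigma$. Condition (a) holds if $\Sigma$ is connected and $h^+(q)\le\nu$ for some $q\in\Sigma$.*

*Proof.* Fix $\gamma>0$. By (3.1), for small $r$ condition (b) remains true with $\Sigma_r$ in place of $\Sigma$ and $2\gamma$ in place of $\gamma$. Apply Proposition 4.2 at level $\nu+2\gamma$, and let $\delta$ and then $\gamma$ tend to $0$.

If $\Sigma$ is connected, every $K\in\mathcal K(\Sigma)$ contains $\Sigma$. The last assertion then follows from (3.2). ∎

## 5. Convergence where $h^+$ is not locally constant

**Lemma 5.1.** *Suppose a smooth function touches $h^+$ from above at $p$, with gradient $b\ne0$ there. Then $X_L(p)\to h^+(p)$ in probability.*

*Proof.* Put $\mu=h^+(p)$. Upper deviations have vanishing probability by the definition of $h^+$. So if the conclusion fails, there are $\gamma,\theta>0$ and a sequence $\mathcal L$ of scales tending to infinity such that
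$$
\mathbb P(X_L(p)<\mu-3\gamma)\ge\theta\qquad\text{for }L\in\mathcal L. \tag{5.1}
$$

*Step 1: a polynomial gain with exponentially high probability.* We show that there is $c>0$ such that, for all large integers $n$,
$$
\limsup_{L\in\mathcal L,\ L\to\infty}\mathbb P\big(X_{nL}(p)>\mu-c/n^2\big)\le e^{-cn}. \tag{5.2}
$$

Let $z_j$ be a lattice point nearest to $-jLb$. Let $E_L$ be the event that
$$
X_L(p,z_j)<\mu-2\gamma\quad\text{for some }j\in\{1,\dots,n-1\}.
$$
Since $b\ne0$, a fixed positive proportion of these points have mutual distances at least $QL$. By (5.1) and the reflected Lemma 3.1(b),
$$
\limsup_{L\in\mathcal L,\ L\to\infty}\mathbb P(E_L^c)\le e^{-cn}. \tag{5.3}
$$

Take $g=\ell_p$ in Lemma 3.2, and put $U_L(t,x)=u_L(t,x)-p\cdot x+\mu t$. On $\Omega_0$, every subsequential limit $U$ satisfies $U(0,\cdot)=0$ and $|DU|\le C$. Choose $M>0$ such that
$$
h^+(p+\xi)\le\mu+b\cdot\xi+M|\xi|^2\qquad\text{for }|\xi|\le C.
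$$
Then $U$ is a supersolution of $\partial_tU+b\cdot DU+M|DU|^2=0$. Comparison with the Hopf–Lax solution gives
$$
U(t,x)\ge\inf_y\Big\{U(s,y)+\frac{|x-y-(t-s)b|^2}{4M(t-s)}\Big\},\qquad0\le s<t. \tag{5.4}
$$
In particular $U\ge0$.

Suppose that $E_L$ occurs along the subsequence defining $U$. Passing to a further subsequence, we may assume that it occurs with the same $j$. By (3.1) there is $r_0>0$, independent of $n$, such that $X_L(p,Ly)\le\mu-\gamma$ for $|y+jb|\le r_0$ and all large $L$ in this subsequence. Using (3.4) with $s=1$, together with $U\ge0$, we get
$$
U(n-j,y)\ge\gamma\qquad\text{for }|y+jb|\le r_0 .
$$
Now (5.4), with $(t,x)=(n,0)$ and $s=n-j$, gives for large $n$
$$
U(n,0)\ge\min\Big\{\gamma,\frac{r_0^2}{4Mn}\Big\}=\frac{r_0^2}{4Mn}.
$$

It follows that, almost surely, the event $E_L\cap\{U_L(n,0)\le r_0^2/(5Mn)\}$ occurs for only finitely many $L\in\mathcal L$. Its probability therefore tends to $0$. Since $X_{nL}(p)=\mu-U_L(n,0)/n$, this and (5.3) prove (5.2).

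*Step 2: the gain persists at all scales.* Set
$$
r=\frac{c_1}{n^2},\qquad q=p-r\frac b{|b|},\qquad\Sigma=\{q\},\qquad\nu=\mu-\frac{r|b|}2,\qquad\delta=r\min\Big\{1,\frac{|b|}4\Big\},
$$
where $c_1>0$ is small and independent of $n$. Then $p\in\Sigma_r$ and $N(\Sigma,r)=1$. For large $n$, (3.2) gives
$$
\sup_{K\in\mathcal K(\Sigma)}h^+(K)\le h^+(q)\le\mu-r|b|+Mr^2<\nu .
$$
If $c_1$ is small enough, then (3.1) and (5.2) give
$$
\liminf_{T\to\infty}\ \sup_{q'\in\Sigma_r}\mathbb P(X_T(q')>\nu)\le e^{-cn}.
$$
For large $n$ this is less than $\delta^{200d}$. Proposition 4.2 applies, with $R$ independent of $n$. It gives $h^+(p)\le\nu+\delta<\mu$, a contradiction. ∎

**Proposition 5.2.** *There is a countable set $\mathcal N\subset\mathbb R$ such that, for either sign,*
$$
h^\pm(p)\notin\mathcal N\quad\Longrightarrow\quad X_L(p)\to h^\pm(p)\ \text{ in probability}.
$$

*Proof.* Let $W$ be the set of $p$ at which $X_L(p)$ does not converge to $h^+(p)$ in probability. It is open by (3.1). Suppose that $B(p_1,s)\subset W$. For $\tau>0$, the function
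$$
p\mapsto h^+(p)-\tau\,\frac{|p-p_1|^2}{s^2-|p-p_1|^2}
$$
attains a maximum in the interior of $B(p_1,s)$. By Lemma 5.1, the subtracted function has zero gradient at that point, so the point is $p_1$. Letting $\tau\to0$ shows that $h^+\le h^+(p_1)$ in the interior of the ball. Exchanging the roles of nearby points, we see that $h^+$ is locally constant on $W$.

Thus $h^+(W)$ is countable. Reflection gives the same conclusion for $h^-$. ∎

## 6. Conical defects raise the lower Hamiltonian

**Proposition 6.1.** *If $h^+(K)>\nu$ and $h^->\nu$ on $\partial K$, then $h^->\nu$ on $K$.*

*Proof.* The hypotheses remain true when $\nu$ is increased slightly. So it suffices to prove that $h^-\ge\nu$ on $K$. Fix $R$ with $K\subset B_R$. Choose $\gamma>0$ such that $h^+(K)>\nu+3\gamma$ and $h^->\nu+3\gamma$ on $\partial K$.

*Step 1: a deterministic statement.* We claim that there are $a\in(0,1)$ and $C_1$ such that the following holds for large $T$, with $L=a^2T$, and for any $T'\ge T$. If
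$$
X_T(K,z)>\nu+2\gamma \tag{6.1}
$$
and
$$
X_L(q,x)\ge\nu+\gamma\quad\text{for all }q\in\partial K,\ x\in B(z,C_1T'), \tag{6.2}
$$
then
$$
X_{T'}(q,z)\ge\nu-CT/T'\quad\text{for all }q\in K. \tag{6.3}
$$

To prove this, regularize the cone by setting
$$
\phi(x)=\max_{q\in K}\Big\{q\cdot(x-z)-\frac{aT}2|q|^2\Big\}.
$$
Then $\ell_K(\cdot-z)-CaT\le\phi\le\ell_K(\cdot-z)$. The gradient $D\phi(x)$ is the projection of $(x-z)/(aT)$ onto $K$. It is $(aT)^{-1}$-Lipschitz, and it belongs to $\partial K$ when $|x-z|>RaT$.

Put $w(t,x)=S_t\phi(x)-\phi(x)+\nu t$. By (S1)–(S3) there is $C_1=C_1(R)$ such that
$$
w(t,x)\le w(s,x)+\max_{B(x,C_1s)}w(t-s,\cdot)+C_1,\qquad1\le s\le t. \tag{6.4}
$$
If $RaT<|x-z|\le C_1T'$, we compare $\phi$ with its tangent plane at $x$. By (S3) and (6.2),
$$
w(L,x)\le-\gamma L+\frac{CL^2}{aT}+C=-(\gamma-Ca)L+C .
$$
If $|x-z|\le RaT$, then (S2) and (6.1) give
$$
w(T,x)\le-2\gamma T+CaT+C .
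$$
Take $a$ small and then $T$ large. For each $x\in B(z,C_1T')$ there is then $s\in\{L,T\}$ with $w(s,x)\le-C_1$.

By (6.4), whenever $t\ge T$ we can pass from $(t,x)$ to a point $(t-s,x')$, with $|x'-x|\le C_1s$, without decreasing $w$. Start at $(T',z)$ and repeat until the time is less than $T$. All points visited lie in $B(z,C_1T')$. At the final point, $w\le CT$ by (S2). Hence $S_{T'}\phi(z)\le-\nu T'+CT$. Since $\ell_q(\cdot-z)\le\phi+CT$ for $q\in K$, (6.3) follows.

*Step 2: finding a defect.* Put $\theta_T=\mathbb P(X_T(K)>\nu+3\gamma)$. Since $h^+(K)>\nu+3\gamma$, there is a sequence $T\to\infty$ along which $\rho(T)/\theta_T\to0$. Fix a large $n$, and along this sequence set
$$
T'=n^2\theta_T^{-1/d}\,T .
$$

The ball $B_{T'/n}$ contains at least $cn^d/\theta_T$ lattice points at mutual distances at least $QT$. By Lemma 3.1(b), with probability at least $1-e^{-cn^d}-o(1)$, one of these points $z$ satisfies (6.1).

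Next, cover $\partial K$ by a fixed fine net, and cover $B_{(C_1+1)T'}$ by a net of lattice points whose mesh is a small multiple of $L$. By (3.1) and the lower bound for $h^-$ on $\partial K$, condition (6.2) holds for every $z\in B_{T'/n}$, outside an event of probability at most
$$
C(T'/L)^d\rho(L)\le Cn^{2d}\rho(T)/\theta_T=o(1).
$$

When (6.1) and (6.2) both hold, (6.3) and (3.1) give $X_{T'}(q)\ge\nu-C/n$ for all $q\in K$. Since $n$ is arbitrary,
$$
\liminf_{t\to\infty}\ \sup_{q\in K}\mathbb P(X_t(q)<\nu-\gamma')=0\qquad\text{for every }\gamma'>0 .
$$
The set $K$ is connected, and it contains a point where $h^->\nu$. The reflected Corollary 4.3 gives $h^-\ge\nu$ on $K$. ∎

## 7. Proof of Theorem 1

Comparison with affine functions gives $X_t(p)\ge\inf_xH(p,x)$. So $h^-$ is coercive.

**Proposition 7.1.** *If $d\ge2$, then $h^-=h^+$.*

*Proof.* Suppose that $h^-(p_0)<h^+(p_0)$. With $\mathcal N$ as in Proposition 5.2, choose $a,b\notin\mathcal N$ such that
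$$
h^-(p_0)<a<b<h^+(p_0).
$$
The set
$$
\Gamma=\{p:\ h^-(p)\le a,\ \ h^+(p)\ge b\}
$$
is nonempty and compact. Let $O$ be the unbounded component of its complement. Then $\emptyset\ne\partial O\subset\partial\Gamma\subset\Gamma$. By continuity,
$$
\text{at every point of }\partial O,\quad h^-=a\ \text{ or }\ h^+=b. \tag{7.1}
$$

We show that the compact set $\Sigma=\partial O\cap\{h^-=a\}$ is empty. Suppose it is not. We check the hypotheses of Corollary 4.3 with $\nu=b$.

By Proposition 5.2, $X_L(q)\to a$ in probability for each $q\in\Sigma$. The convergence is uniform on $\Sigma$ by (3.1). This gives hypothesis (b).

For hypothesis (a), suppose that $K\in\mathcal K(\Sigma)$ and $h^+(K)>b$. By (3.2), $h^+>b$ at every point of $K$. By (7.1), any point of $\partial K\cap\partial O$ would then belong to $\Sigma$. Hence $\partial K\cap\partial O=\emptyset$.

The interior of $K$ contains a point of $\Sigma\subset\partial O$, so it meets $O$. Since $O$ is connected and unbounded, it also meets $\partial K$. The boundary of a convex body in dimension $d\ge2$ is connected. Therefore $\partial K\subset O$.

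In particular $\partial K$ avoids $\Gamma$. Since $h^+>b$ on $\partial K$, this forces $h^->a$ on $\partial K$. Proposition 6.1 now gives $h^->a$ on $K$, which contradicts $K\cap\Sigma\ne\emptyset$. So hypothesis (a) holds.

Corollary 4.3 gives $h^+\le b$ on $\Sigma$. Since $\Sigma\subset\Gamma$, every $q\in\Sigma$ satisfies both $h^-(q)=a$ and $h^+(q)=b$. By Proposition 5.2, $X_L(q)$ converges in probability both to $a$ and to $b$. This is impossible, so $\Sigma=\emptyset$.

This argument used only (S1)–(S5), (M) and the compactness of $\Gamma$. It therefore applies to the reflected semigroup, with the levels $-b<-a$ and the set $-\Gamma$. The conclusion is that $\partial O\cap\{h^+=b\}=\emptyset$. By (7.1), $\partial O$ is empty, a contradiction. ∎

Set $\overline H=h^-=h^+$. Lemma 3.2 and uniqueness for the effective equation give convergence on $\Omega_0$ for every Lipschitz $g$. Uniformly continuous functions are uniform limits of Lipschitz functions, and all the solution operators are contractions in the uniform norm. So convergence holds on $\Omega_0$ for every uniformly continuous $g$.

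It remains to remove the extra Lipschitz assumption in case (I). Let $H_n$ be the mollification of $H$ in $(p,x)$ at scale $1/n$. Its semigroup satisfies (S1)–(S5) with respect to the original $\sigma$-fields. So it homogenizes almost surely, with some effective Hamiltonian $\overline H_n$.

The functions $H_n$ are coercive and locally bounded in $p$, uniformly in $n$. For Lipschitz $g$, the corresponding solutions $u_n^\varepsilon$ therefore have a Lipschitz bound $R$ independent of $n$ and $\varepsilon$. By comparison,
$$
|u_n^\varepsilon(t,x)-u^\varepsilon(t,x)|\le t\sup_{B_R\times\mathbb R^d}|H_n-H|,
$$
and the supremum tends to $0$ at a deterministic rate. Taking $g$ linear shows that $\overline H_n$ converges locally uniformly to a continuous coercive function $\overline H$. The same estimate, together with stability for the effective equations, gives homogenization for $H$ with Lipschitz data. General data follow by approximation as before. This completes the proof of Theorem 1. ∎

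## 8. Proof of Theorem 2

**The medium.** For $i\in\{1,2\}$ and $k\ge1$, take independent Poisson point processes in $\mathbb R^2$ of intensity $k^{-1}4^{-k}$. Center at each point a segment of length $2\cdot2^k$ parallel to $e_i$. We say that it has generation $k$. Let $\Xi_{i,k}$ be the union of these segments, and define
$$
\chi_{i,k}(x)=\min\{1,(15-\operatorname{dist}(x,\Xi_{i,k}))_+\},
$$
$$
V_0=0,\qquad V_k=\max\big\{\min\{V_{k-1},1-2\chi_{1,k}\},\ 2\chi_{2,k}-1\big\},\qquad V=\limsup_{k\to\infty}V_k .
$$
The field $V$ is stationary and $2$-Lipschitz, with values in $[-1,1]$.

Suppose $x$ is within distance $14$ of a horizontal segment of generation $k$, and no vertical segment of generation at least $k$ is within distance $15$ of $x$. Then $V(x)=-1$. With the two directions exchanged, the same conditions give $V(x)=1$.

Set
$$
H(p,x)=|p_2|-|p_1|+(|p|-4)_+^2-V(x).
$$
This satisfies (II) with $m=2$.

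**Mixing.** If $1\le L\le C2^k$, the expected number of segments of generation at least $k$ within distance $15$ of $B_L$ is at most
$$
\sum_{j\ge k}\frac{CL2^j}{j4^j}\le\frac Ck. \tag{8.1}
$$
The restrictions of $V$ to $B_L$ and to $\mathbb R^2\setminus B_{2L}$ are determined by the segments within distance $15$ of these sets. They become independent if we delete all segments that are within distance $15$ of both. Such segments have length at least $L-30$. By (8.1), the probability that one exists is $O(1/\log L)$. Thus $\alpha(L)=O(1/\log L)$.

**Large segments near the origin.** Let $E_k$ be the event that some horizontal segment of generation $k$ has its center in $B_{2^k/100}$. These events are independent, and $\mathbb P(E_k)\ge c/k$. So infinitely many of them occur almost surely.

Let $E_k'$ be the event that no vertical segment of generation at least $k$ comes within distance $15$ of $B_{2^{k+1}}$. These events are independent of the horizontal segments, and $\mathbb P(E_k')\to1$ by (8.1). Conditioning on the horizontal segments and using Fatou's lemma, we see that $E_k\cap E_k'$ occurs infinitely often almost surely.

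**A supersolution.** Suppose that $E_k\cap E_k'$ occurs, with $T=2^k$ large. Let $y=x-z$, where $z\in B_{T/100}$ is the center of the horizontal segment. Then $V=-1$ on the rectangle $\{|y_1|\le T,\ |y_2|\le14\}$.

Choose a convex $\zeta\in C^2(\mathbb R)$ with $\zeta=0$ on $(-\infty,-14]$, $\zeta'=1$ on $[0,\infty)$, and $\zeta''\le1/7$. Put
$$
\psi(t,x)=-\frac t2+3\sqrt{14^2+y_2^2}+\sum_\pm\zeta(\pm y_1-T+4t).
$$
Then $\psi(0,\cdot)\ge0$, $|D\psi|\le4$ and $0\le\Delta\psi\le1/2$. Hence, for $A=0$ or $A=I$,
$$
\partial_t\psi-\operatorname{tr}(AD^2\psi)+H(D\psi,x)\ \ge\ -1-V(x)+|\partial_2\psi|+3\sum_\pm\zeta'(\pm y_1-T+4t).
$$
Inside the rectangle the right side is nonnegative, because $V=-1$. Outside it, the last two terms add up to at least $2$. So $\psi$ is a supersolution, and for large $T$,
$$
(S_{T/8}0)(0)\le\psi(T/8,0)\le-\frac T{16}+42+\frac{3T}{100}\le-\frac T{32}.
$$
Thus $u^\varepsilon(1,0)\le-1/4$ for $\varepsilon=8/T$.

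The same argument applies to vertical segments. Exchanging the coordinates in $\psi$ and changing its sign gives a subsolution. This yields $u^\varepsilon(1,0)\ge1/4$ along another sequence $\varepsilon\to0$. ∎
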